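# Integer measures in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit distributions of uniformly bounded Galois orbits of integral points on an arbitrary affine arithmetic variety. This was known only in dimension one. We deduce a Fekete–Szegő theorem and a classification of Thom's integer measures in any number of variables.

## 1. Introduction

Thom [Th] calls a probability measure on $\mathbb C$ an *integer measure* if it is a weak limit of root distributions of monic integer polynomials with uniformly bounded roots. His main theorem says that the equilibrium measure of a conjugation-invariant compact set of capacity at least $1$ is an integer measure. The best subsequent results are the following.

* Smith [Sm] (on $\mathbb R$) and Orloski–Sardari [OS] (on $\mathbb C$) characterized the limits of distinct, uniformly bounded Galois orbits of algebraic integers. They are the conjugation-invariant measures with $\int\log|f|\,d\mu\ge0$ for all nonzero $f\in\mathbb Z[x]$. Burgos Gil, Menares, Qu and Sombra [BMQS] treated noncompact supports.
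* Qu and Yang [QYa] extended the characterization to arbitrary curves.
* In higher dimension, Chinburg [Chi] gave an obstruction to the existence of a Zariski dense set of orbits near a compact set. Chinburg, Moret-Bailly, Pappas and Taylor [CMPT] gave a sufficient condition, and asked whether the two conditions are complementary. Szachniewicz [Sz] proved an approximation theorem in every dimension, but his points need not be integral and their conjugates need not stay bounded.

We prove the characterization in every dimension.

Let $A$ be a finitely generated domain of characteristic zero. Put $\mathcal U=\operatorname{Spec}A$ and assume $d=\dim\mathcal U_{\mathbb Q}\ge1$. For $x\in\mathcal U(\overline{\mathbb Z})$, let $\delta_x$ be the uniform probability measure on the Galois orbit of $x$ in $\mathcal U(\mathbb C)$. A sequence is *generic* if each nonzero $f\in A$ vanishes at only finitely many of its terms.

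**Theorem 1.** Let $\mu$ be a compactly supported, conjugation-invariant probability measure on $\mathcal U(\mathbb C)$. Let $U$ be a relatively compact open neighbourhood of its support. The following are equivalent.

(a) $\int\log|f|\,d\mu\ge0$ for every nonzero $f\in A$.

(b) There is a generic sequence $x_n\in\mathcal U(\overline{\mathbb Z})$, with all conjugates in $U$, such that $\delta_{x_n}\to\mu$ weakly.

The new case is $d\ge2$, including $A=\mathbb Z[x,y]$.

**Corollary 2 (Fekete–Szegő in every dimension).** Let $K\subset\mathcal U(\mathbb C)$ be nonempty, compact and conjugation-invariant. Exactly one of the following holds.

1. Some nonzero $f\in A$ has $\|f\|_K<1$.
2. For every neighbourhood $U$ of $K$, the integral points with all conjugates in $U$ are Zariski dense.

Extending Thom's definition, call a probability measure on $\mathbb C^m$ an *integer measure* if it is a weak limit of rational convex combinations of measures $\delta_x$, $x\in\overline{\mathbb Z}^m$, with uniformly bounded supports. For a prime ideal $\mathfrak p\subset\mathbb Z[x_1,\dots,x_m]$, let $G_{\mathfrak p}$ be the set of $z\in\mathbb C^m$ with $\{f:f(z)=0\}=\mathfrak p$.

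**Corollary 3.** A compactly supported, conjugation-invariant probability measure $\mu$ on $\mathbb C^m$ is an integer measure if and only if $\int_{G_{\mathfrak p}}\log|f|\,d\mu\ge0$ for all $\mathfrak p$ and all $f\notin\mathfrak p$.

Thom's theorem follows from the case $A=\mathbb Z[x]$, since $\int\log|f|\,d\mu_K\ge\deg f\cdot\log\operatorname{cap}K$. We do not treat total reality or prescribed $p$-adic distributions, which [QYa] handles on curves.

**Method.** We construct a curve carrying a measure that is close to $\mu$ and satisfies (a) exactly, and then apply [QYa]. Sections 3 and 4 produce an ample arithmetic divisor whose intersection numbers almost ignore the boundary. Section 5 constructs a barrier that absorbs the remaining error. Section 6 shows that the barrier survives on suitable hypersurfaces.

Several ideas are borrowed. The variation of volumes follows Yuan, Chen and Szachniewicz. Differentiating small polynomials appears in [OS]. Approximating envelopes by Monge–Ampère equations is due to Berman [B2]. Lemma 10 is modelled on the envelope method of Guedj–Lu [GL]. The rounding of sections follows Charles [Cha] and Qu–Yin [QYi].

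## 2. Conventions and quoted results

Let $F=\operatorname{Frac}A$. A *model* is a normal projective flat $\mathbb Z$-scheme with function field $F$. A *divisor* $D$ is an arithmetic $\mathbb R$-Cartier divisor on some model, identified with its pullbacks. Its Green function $g_D$ is locally $-\log|\text{equation}|$ plus a continuous function. If that function is smooth, we call $D$ *smooth*. All archimedean data are conjugation-invariant.

A function $\psi$ is regarded as the divisor $(0,\psi)$. For $f\in F^\times$, we write $\log|f|$ for $(-\operatorname{div}f,\log|f|)$. For a nonarchimedean absolute value $v$ of $F$, put $D(v)=-\log|\text{local equation}|_v$. A prime divisor $E$ gives $|f|_E=e^{-\operatorname{ord}_Ef}$, so $D(E)$ is the coefficient of $E$. We write $D\ge0$ if $g_D\ge0$ and all $D(v)\ge0$. Put
$$\hat H^0(D)=\{f:\log|f|\le D\}\cup\{0\},\qquad \operatorname{vol}D=\limsup_n\frac{\log\#\hat H^0(nD)}{n^{d+1}/(d+1)!}.$$

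Finite maxima $\max_jq_j\log|f_j|$ with $q_j\in\mathbb Q_{>0}$ are nef divisors. *Ample* means relatively ample and smooth, with positive curvature, and with the sections of high multiples generated by sections of norm less than $1$. Writing $(\cdots|E)$ for arithmetic intersection numbers on $E$, we have
$$M_1\cdots M_d\cdot D=\sum_ED(E)(M_1\cdots M_d|E)+\int g_D\,c_1(M_1)\cdots c_1(M_d).\tag{2.1}$$

We use the following results. For (A1)–(A3) see [Yu, Che, Mo, Ik].

**(A1)** The volume is continuous and birationally invariant, $\operatorname{vol}^{1/(d+1)}$ is concave on big divisors, and $\operatorname{vol}M=M^{d+1}$ for nef $M$. Differentiating the concavity inequality gives, for $M$ ample and $L$ smooth and big,
$$M^dL\ge(M^{d+1})^{d/(d+1)}(\operatorname{vol}L)^{1/(d+1)}.\tag{2.2}$$
The analogous statements hold over finite fields.

**(A2)** For nef $M_1,M_2$, we have $\operatorname{vol}(M_1-M_2)\ge M_1^{d+1}-(d+1)M_1^dM_2$.

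**(A3)** If $L$ is big, the volumes of the divisors $\frac1n\max_{s\in\hat H^0(nL)}\log|s|$ come arbitrarily close to $\operatorname{vol}L$. This is arithmetic Fujita approximation: take an ample approximation below $L$ and round its peak sections to integral ones.

**(A4)** On a compact Kähler manifold $(Y,\theta)$, the $\theta$-plurisubharmonic functions that are nonpositive on a fixed open set meeting every component are uniformly bounded above.

**(A5)** (Donaldson [Do]; see [SD, Theorem 5].) High powers $M^k$ of a positive line bundle on a compact complex manifold have holomorphic sections with $\|s_k\|\le1$ and $\|s_k\|+k^{-1/2}\|\nabla s_k\|\ge c>0$ everywhere, where $c$ is independent of $k$.

**(A6)** (Qu–Yang [QYa, Theorem A].) Let $\mathcal V$ be a normal quasi-projective arithmetic surface with nonprojective generic fibre. Let $\nu$ be a compactly supported, conjugation-invariant probability measure on $\mathcal V(\mathbb C)$ with $\int\log|f|\,d\nu\ge0$ for all nonzero $f\in\mathcal O(\mathcal V)$. Then $\nu$ is the limit distribution of a sequence of distinct integral points whose orbits lie in any prescribed compact neighbourhood of $\operatorname{supp}\nu$.

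**Lemma 4.** Let $Y$ be an integral closed subscheme of a model, not contained in the support of a divisor $H$ on that model. Let $E$ be a prime divisor on a normal birational model of $Y$. Then $|\operatorname{ord}_E(f|_Y)|\le Cn$ for all $f\in\hat H^0(nH)$ with $f|_Y\ne0$.

*Proof.* The restriction of $nH-\log|f|$ is effective. Intersect it with the appropriate power of an ample divisor. ∎

## 3. Choosing a weight

The implication (b)⇒(a) holds because nonzero algebraic integers have norm of modulus at least $1$, and $\log|f|$ is upper semicontinuous. From now on assume (a).

We may assume $A$ normal. Indeed, let $c\ne0$ lie in the conductor. Then $\mu\{c=0\}=0$, so $\mu$ lifts to the normalization. The lift satisfies (a), as one sees by applying (a) to $cf^n$ and letting $n\to\infty$. By (A6) we may now assume $d\ge2$.

The support of $\mu$ meets every component of $\mathcal U(\mathbb C)$. Otherwise Dirichlet's theorem gives a unit of the constant field with modulus less than $1$ on the support.

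Fix generators $x_1,\dots,x_m$ of $A$, so that $\mathcal U(\mathbb C)\subset\mathbb C^m$. Let $\mathcal X$ be the normalized closure of $\mathcal U$ in $\mathbb P^m_{\mathbb Z}$, and let $H=\log\max(1,|2|,|x_1|,\dots,|x_m|)$. This divisor is big. The *boundary* $\partial$ of a scheme over $\mathcal X$ is the preimage of $\mathcal X\setminus\mathcal U$.

We may assume $U$ conjugation-invariant. Fix a finite-dimensional space $\Psi$ of invariant real functions in $C_c^\infty(\mathbb C^m)$, containing a function $\mathbf 1$ equal to $1$ near $\overline U$. Let $\|\psi\|$ be the maximum of the supremum norm and the Lipschitz constant. Fix $0<\varepsilon<1/(10\|\mathbf 1\|)$.

**Lemma 5.** Let $K_0\subset\mathcal U(\mathbb C)$ be compact, $0\ne h\in A$, and $r>0$. There is a compact set $K^\circ$ of smooth points, disjoint from $\{h=0\}$ and within distance $r$ of $K_0$, such that
$$|f(z)|\le\sup_{K^\circ\cap B(z,r)}|f|\qquad(z\in K_0,\ f\in A).$$

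*Proof.* On a resolution, each point above $K_0$ is the centre of a small analytic disc whose boundary avoids the preimages of $\{h=0\}$ and of the singular locus. Small translates of the disc have the same property. Use compactness and the maximum principle. ∎

Let $B$ be normal and finitely generated, with $A\subset B\subset A[1/h]$. Let $K\subset U\setminus\{h=0\}$ be an invariant finite union of closed coordinate balls in the smooth locus, meeting every component. Call $(B,K)$ *good* if some compact $K^\circ\subset\operatorname{int}K$ satisfies $\|f\|_{K^\circ}\ge1$ for all nonzero $f\in B$. Define $H_B$ like $H$, using generators of $B$.

**Lemma 6.** Let $(B,K)$ be good.

1. If $f\in B$, $n\ge1$ and $\|f\|_K\le e^n$, then $\log|f|\le CnH_B$.
2. Let $D$ have the same finite part as $H_B$, with $g_D=\operatorname{dist}(\cdot,K)^{1/2}$ near $K$ and $g_D>0$ off $K$. For $g\in\Psi$ and $t\ge C(1+\|g\|)$,
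$$\hat H^0(n(tD+g))=\{f\in B:|f|\le e^{ng}\text{ on }K\}.$$

*Proof.* At most $\exp(Ck^{d+1})$ elements of $B$ have $\|f\|_K\le e^k$. Indeed, cover $K^\circ$ by finitely many small polydiscs. Taylor coefficients of order at most $Ck$, known to precision $e^{-Ck}$, determine $f$ on $K^\circ$ to within less than $1$, and hence determine $f$.

Let $E$ be a component of $H_B$, let $J$ be an integer, and put $k=Jn$. Suppose $f$ as in (1) has a pole of order greater than $C_0k$ along $E$. If $C_0$ is large, Lemma 4 shows that the sums $\sum_{j<J}P_jf^j$, with $P_j\in\hat H^0(kH_B)$, are distinct. There are at least $\exp(cJk^{d+1})$ of them, and their norms on $K$ are at most $e^{Ck}$. This is impossible when $J$ is a large constant. Thus (1) holds at the nonarchimedean places, and (A4) gives it at infinity.

For (2), suppose $|f|\le e^{ng}$ on $K$. A point at small distance $\rho$ from $K$ lies in the $(1+C\sqrt\rho)$-fold dilate of a ball of radius $\sqrt\rho$ contained in $K$. Part (1) bounds $f$ on the double of that ball. The three-circles theorem gives $\log|f|\le n(g+C(1+\|g\|)\sqrt\rho)$ at the point. Away from $K$, use (1). The reverse inclusion follows from normality. ∎

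Write $V_{B,K}(g)=\operatorname{vol}(tD+g)$ for large $t$. This is continuous on $\Psi$, positive at $\mathbf 1$, and at most $C(1+\|g\|)^{d+1}$.

**Proposition 7.** There are algebraically independent $t_1,\dots,t_d\in A$, a nonzero $h\in\mathbb Z[t]$, a good pair $(B,K)$ for this $h$, and $g\in\Psi$ with the following properties. The ring $R=A[1/h]$ is finite étale and monogenic over $\mathbb Z[t,1/h]$. With
$$V=V_{B,K}(g),\qquad\Lambda=\log\max(1,|2|,|t_1|,\dots,|t_d|,|1/h|),$$
we have:

1. $V>0$, and $V_{B,K}(g+\psi)\le V\exp\left(\int\psi\,d\mu+3\varepsilon\|\psi\|\right)$ for all small $\psi\in\Psi$;
2. some $f_0\in A\cap R^\times$ and $n_0\ge1$ satisfy $|f_0|<e^{n_0g}$ on $K$;
3. $\Lambda(v)\le CD(v)$ whenever $H(v)>0$.

*Proof.* Apply Lemma 5 to $\operatorname{supp}\mu$ with small $r\le\varepsilon$, and cover the resulting set by small balls. By (a), this gives a good pair $(A,K_1)$. Put $V_1=V_{A,K_1}$.

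If $V_1(g)>0$, some nonzero $f\in A$ has $\log|f|\le n(g+\varepsilon\|g\|)$ on $\operatorname{supp}\mu$. Hence $\int g\,d\mu\ge-\varepsilon\|g\|$. It follows that $\log V_1(g)-\int g\,d\mu-2\varepsilon\|g\|$ attains its maximum, at $g_1$ say. Then
$$V_1(g_1+\psi)\le V_1(g_1)\exp\Big(\int\psi\,d\mu+2\varepsilon\|\psi\|\Big).\tag{3.1}$$
By continuity of $V_1$, some nonzero $f_0\in A$ has $|f_0|<e^{n_0g_1}$ on $K_1$. Choose $t$ and $h$ so that $R$ is as stated and $f_0\in R^\times$.

Apply Lemma 5 to $K_1,h$ and a small $r$, obtaining $K^\circ$. Cover it by the interiors of small closed balls with union $K$.

On each component $Y$ of $\{h=0\}\subset\mathcal U$, choose a closed point $y$ at which $Y$ and $\mathcal U$ are regular and which lies on no other component. Let $J$ be the product of the maximal ideals of these points. For a large integer $a$, let $B$ be the normalization of $A[J^a/h]$.

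The ring $A/J^a$ is finite, so $J^a$ contains a monic integer polynomial $q_i(x_i)$ for each $i$. If $|x_i|_v>1$, then $|1/h|_v\le|q_i(x_i)/h|_v$. This proves (3).

We claim that, with $C$ independent of $a$ and $r$,
$$f\in B,\quad\|f\|_{K^\circ}\le e^n\quad\Longrightarrow\quad h^{\lceil Cn/a\rceil}f\in A\qquad(n\ge1).\tag{3.2}$$
Suppose $f\notin A$. Choose $Y$ maximizing $b/l$, where $b=-\operatorname{ord}_Yf$ and $l=\operatorname{ord}_Yh$. Then $G=f^lh^b$ lies in $A$ and $G|_Y\ne0$. At $y$, take the monomial valuation giving weight $a/l$ to a local equation of $Y$ and weight $1$ to the other regular parameters. It is nonnegative on $B$ and takes the value $a$ on $h$. Hence $\operatorname{ord}_y(G|_Y)\ge ab$. On the other hand, $\|G\|_{K_1}\le e^{C(n+b)}$. Lemmas 6 and 4 give $ab\le C(n+b)$, which proves (3.2).

If $f\in B$ has $\|f\|_{K^\circ}<1$, then (3.2) applied to its powers gives $f\in A$, so $f=0$. Thus $(B,K)$ is good.

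Lemma 6(2) for $(A,K_1)$, Lemma 5 and (3.2) give
$$V_1(g-o(1)\mathbf 1)\le V_{B,K}(g)\le V_1(g+o(1)\mathbf 1)$$
locally uniformly in $g$, as $r\to0$ and $a\to\infty$. Fix a small closed ball about $g_1$. By (3.1), for suitable $r,a$ the function
$$\log V_{B,K}(g)-\int g\,d\mu-3\varepsilon\|g-g_1\|$$
attains its maximum on that ball at an interior point $g$. This proves (1). Property (2) holds if the ball and $r$ are small. ∎

In Sections 4 and 5, constants $c,C>0$ may depend on all the data fixed so far. They do not depend on the parameters $\delta,\gamma,\eta$ introduced below.

## 4. A polarization concentrated in $U$

Every nonzero $f\in R$ satisfies $\log|f|\le C_f\Lambda$, and $\Lambda+\log|h|\le CH$. By Proposition 7(2), for a large integer $t_0$ and a small rational $c_0>0$, the divisor
$$L=t_0D+g-\tfrac1{n_0}\log|f_0|-c_0\log|h|$$
therefore satisfies
$$c_0\Lambda\le L\le C\Lambda,\qquad\operatorname{vol}L=V.$$
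Its Green function is $\frac12$-Hölder near $K$. By Lemma 6 applied to powers, an inequality $\log|f|\le\lambda L$ with $\lambda\in\mathbb Q_{>0}$ need only be checked on $K$ and at the nonarchimedean places.

Write $\operatorname{cont}P$ for the content of an integer polynomial. For nef $M_0$, call a prime divisor $E$ *essential* if $(M_0^d|E)>0$ or $\deg_{M_0}E_{\mathbb Q}>0$.

**Lemma 8.** For small $\delta>0$ there is a divisor $M_0=\max_jq_j\log|f_j|$, with $f_j\in R$, such that $c_0\Lambda\le M_0\le L$ and $M_0^{d+1}\ge V-\delta$. Moreover, for every essential $E$ with $\Lambda(E)>0$ and every nonzero $P\in\mathbb Z[t]$,
$$\operatorname{ord}_EP\le\operatorname{ord}_E(\operatorname{cont}P)+C\log(1/\delta)\,\deg P\,\Lambda(E).\tag{4.1}$$

*Proof.* By étaleness, the divided derivatives $\partial_\alpha=\partial_t^\alpha/\alpha!$ preserve $R$. For each $f\in R$,
$$\log|\partial_\alpha f|_v\le C_f|\alpha|\Lambda(v)\qquad(\alpha\ne0,\ \text{all }v).$$
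This is clear for $t_i$ and $1/h$. It follows from Hensel's lemma for the remaining generator, and it is preserved by sums and products.

Consequently, for $T$ larger than a constant and $\Lambda(v)>0$, the Gauss norm
$$|f|_{v[T]}=\max_\alpha|\partial_\alpha f|_v\,e^{-T|\alpha|\Lambda(v)}$$
defines an absolute value of $F$, which dominates $v$ on $R$. The finite part of $L$ is nonnegative and is a finite maximum of terms $q\log|f|$ with $f\in R$ and $q>0$. So $L(v[T_0])=L(v)$ for a large constant $T_0$. For $s\in\hat H^0(nL)$ this yields
$$\log|\partial_\alpha s|_v\le nL(v)+T_0|\alpha|\Lambda(v).\tag{4.2}$$
This also holds trivially if $\Lambda(v)=0$.

On $K$, Cauchy's inequality with radius $r$ gives $\log|\partial_\alpha s|\le n(g_L+C\sqrt r)+|\alpha|\log(1/r)$. Thus
$$\log|\partial_\alpha s|\le(n'+T|\alpha|)L$$
for rational numbers $n'=n(1+O(\sqrt r))$ and $T\asymp\log(1/r)$.

Take $r=c\delta^2$, choose $n$ by (A3) with error $\delta/2$, and put
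$$M_0=\max\Big(c_0\Lambda,\ \max_{s\in\hat H^0(nL),\,|\alpha|\le n}\frac{\log|\partial_\alpha s|}{n'+T|\alpha|}\Big).$$
The bounds on $M_0$ and on its volume follow.

The inequality $\log|\partial_\alpha s|_v\le(n'+T|\alpha|)M_0(v)$ holds for all $\alpha$. For $|\alpha|>n$ this follows from (4.2), since $T$ is large. Now $\partial_\beta\partial_\alpha$ is an integer multiple of $\partial_{\alpha+\beta}$, and $M_0\le C\Lambda$. Hence $v'=v[CT]$ satisfies
$$M_0(v')=M_0(v),\qquad\Lambda(v')=\Lambda(v).$$

Let $v$ correspond to $E$ as in the statement. Write $M_0=\frac1l\max\log|\phi_j|$ with $\phi_j\in R$ and $|\phi_0|_v$ maximal. Then $|\phi_0|_{v'}=|\phi_0|_v$. The map to projective space given by the $\phi_j$ is generically finite. It does not contract $E$, by the projection formula.

Let $O\subset R[1/\phi_0]$ be the integral closure of $\mathbb Z[(\phi_j/\phi_0)_j]$ in $F$. The centre of $v$ on $O$ has height one, and $|\cdot|_v\le|\cdot|_{v'}\le1$ on $O$. The centre of $v'$ is a nonzero prime contained in that of $v$, so the centres coincide. Thus $v'$ is a power of $v$. Since $\Lambda(v')=\Lambda(v)>0$, we get $v'=v$.

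Taylor's formula expresses the coefficients of $P$ through the $\partial_\alpha P$ and the $t_i$. It therefore bounds them by $|P|_v\exp((CT+1)\deg P\,\Lambda(v))$. This is (4.1). ∎

Fix a smooth function $0\le\chi\le1$, equal to $1$ near $K$ and compactly supported in $U$. For a smooth nef $M$ with curvature $\omega$, a finite set $S$ of primes, and an effective $\Delta$, put
$$\operatorname{out}(\Delta)=\sum_{E\subset\partial}\Delta(E)(M^d|E)+\int(1-\chi)g_\Delta\,\omega^d,$$
$$\operatorname{in}(\Delta)=\sum_{E\not\subset\partial,\ E\text{ vertical over }S}\Delta(E)(M^d|E).$$
On an alteration of $\mathcal X$, we divide all intersection numbers, volumes and integrals by the degree of the alteration.

**Proposition 9.** For every small $\eta>0$ there are a regular projective alteration $\mathcal Y\to\mathcal X$ with $\sqrt{-1}\in\mathcal O(\mathcal Y)$, a finite set $S$, and an ample $\mathbb Q$-divisor $M$ on $\mathcal Y$ such that:

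1. $c\le M^{d+1}\le C$, $\int\omega^d\le C$, and $M-c$ is big;
2. $\int(1-\chi)\omega^d\le\eta$, and $\left|\frac{d+1}V\int\psi\,\omega^d-\int\psi\,d\mu\right|\le4\varepsilon\|\psi\|$ for $\psi\in\Psi$;
3. $\operatorname{out}(\Delta)\le\eta+C\operatorname{in}(\Delta)$ for every effective $\Delta=M-\frac1k\log|G|$.

*Proof.* **Construction.** Take $M_0$ from Lemma 8, on a sufficiently high generically smooth model $\mathcal X_0$ over $\mathcal X$. Let $S$ be the set of primes below the vertical components of its boundary. In what follows $o(1)$ refers to $\gamma\to0$ with $\delta$ fixed, and $\gamma\le\delta$ is rational.

Choose an ample $\mathbb Q$-divisor $H_0\le M_0$. Choose a smooth nef $M_0'$ with $M_0\le M_0'\le M_0+\gamma$, by replacing the archimedean maximum with an $\ell^{2p}$ norm. Then $M_1=(1-\gamma)M_0'+\gamma H_0$ is ample. Let $\omega_1$ be its curvature.

By (A4), there is $C_\delta$, independent of $\gamma$, that bounds above every $\omega_1$-plurisubharmonic function that is at most $1$ on $K$. Choose a smooth $q\ge0$, zero on $K$ and equal to $C_\delta+1$ on $\operatorname{supp}(1-\chi)$. By the Aubin–Yau theorem [Ya], for $\beta>0$ there is a unique smooth $w$ with
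$$\omega:=\omega_1+dd^cw>0,\qquad\omega^d=e^{\beta(w-q)}\omega_1^d.$$
The maximum principle gives $0\le w\le q+O(1/\beta)$ as $\beta\to\infty$. For large $\beta$ we thus have $w\le\gamma$ on $K$ and $w\le C_\delta$ everywhere. In particular $\omega^d\le e^{-\beta}\omega_1^d$ on $\operatorname{supp}(1-\chi)$.

Put $M=M_1+w$. It is ample, and $M^{d+1}\ge V-2\delta$ for small $\gamma$. Since $M_0\ge c_0\Lambda$, the divisor $M-c$ is big. Also $M\le L+sD+3\gamma$ for large $s$. Hence
$$\operatorname{vol}(M+\psi+s'D)\le V_{B,K}(g+\psi+3\gamma\mathbf 1)\qquad(s'\ge0).\tag{4.3}$$
For $\Delta$ as in (3), the bound $\int g_\Delta\omega_1^d\le M_1^dM$ is uniform in $\beta$ and $\Delta$. Increasing $\beta$, we obtain
$$\int(1-\chi)(1+g_\Delta)\,\omega^d\le\gamma.\tag{4.4}$$

**Variation.** For any fixed nef $N$, the divisor $CL-N$ is big for large $C$. So
$$(M+N)^{d+1}\le V_{B,K}((C+1)g+3\gamma\mathbf 1).$$
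All mixed products of $M$ with fixed nef divisors are therefore bounded. By (A2), each fixed smooth $N$ satisfies
$$\operatorname{vol}(M+\tau N)\ge V-2\delta+(d+1)\tau M^dN-C_N\tau^2\qquad(0\le\tau\le1).$$
The constant is uniform for $N$ in the unit ball of $\Psi$.

Take $\tau=\sqrt\delta$ and $N=\pm\psi$. Comparing with (4.3) and Proposition 7(1) gives
$$\Big|\frac{d+1}V\int\psi\,\omega^d-\int\psi\,d\mu\Big|\le(3\varepsilon+C\sqrt\delta)\|\psi\|.$$
Together with (4.3) and (4.4), this proves (1) and (2) on $\mathcal X_0$.

Next let $N$ be smooth and effective, with the same finite part as $D$ and with $g_N=0$ near $K$. Then $N\le CD$, and the same comparison gives $M^dN\le C\sqrt\delta$. By Proposition 7(3),
$$\sum_{E\subset\partial}\Lambda(E)(M^d|E)\le C\sqrt\delta.\tag{4.5}$$

**Property (3).** Let $\Delta=M-\frac1k\log|G|\ge0$. Intersecting with $H_0^d$ bounds $\Delta(E)$ independently of $G$ and $\gamma$. If $E$ is inessential, then $(M^d|E)=o(1)$, because $0\le w\le C_\delta$. So the inessential boundary components contribute $o(1)$ to $\operatorname{out}(\Delta)$.

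We have $\log|G|\le Ck\Lambda$ on $K$ and at the nonarchimedean places, hence everywhere by (A4). Since $\Lambda$ comes from $\mathbb Q(t)$, the conjugates of $G$ over $\mathbb Q(t)$ obey the same bound. Therefore $\operatorname{Norm}_{F/\mathbb Q(t)}G=P/h^l$ with $P\in\mathbb Z[t]$, where $l$, $\deg P$ and $\log\operatorname{cont}P$ are all at most $Ck$. Moreover $\operatorname{ord}_EG\le\operatorname{ord}_EP+Ck\Lambda(E)$.

Boundary components have $\Lambda(E)>0$, since $H\le C\Lambda$. For the essential ones, (4.1) gives
$$\Delta(E)\le C\log(1/\delta)\Lambda(E)+\tfrac1k\operatorname{ord}_E(\operatorname{cont}P).$$
The last term vanishes unless $E$ lies over some $p\in S$. If $p\mid h$, then $1/p\in R$, so $\operatorname{ord}_Ep\le C\Lambda(E)$ and the first term absorbs the last.

If $p\nmid h$, let $E'$ run over the components of $\operatorname{Spec}R/p$. They define nonboundary prime divisors of $\mathcal X_0$ with $M_0(E')=0$. Thus
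$$\tfrac1k\operatorname{ord}_p(\operatorname{cont}P)\le\frac Ck\sum_{E'}\operatorname{ord}_{E'}G=C\sum_{E'}\Delta(E')+o(1).$$
The effective divisor $M_0-c_0\Lambda$ does not contain $E'$, so
$$(M^d|E')\ge c_0^d(\Lambda^d|E')-o(1)\ge c\log p.$$
Finally, $\sum_E\operatorname{ord}_E(p)(M^d|E)=\log p\int\omega^d\le C\log p$. The content terms therefore contribute at most $C\operatorname{in}(\Delta)+o(1)$. With (4.4) and (4.5),
$$\operatorname{out}(\Delta)\le C\sqrt\delta\log(1/\delta)+o(1)+C\operatorname{in}(\Delta).$$
Choose $\delta$ and then $\gamma$ so small that (1)–(3) hold on $\mathcal X_0$ with room to spare.

**Regularity.** By de Jong [dJ, Theorem 8.2], there is a regular projective alteration $\pi:\mathcal Y\to\mathcal X_0$, which we may take over $\mathbb Z[\sqrt{-1}]$. The divisor $\pi^*M$ satisfies (1)–(3). For (3), take the norm of $G$ and use the projection formula.

Choose an ample $\mathbb Q$-divisor $H_1\le\pi^*M$, and replace $\pi^*M$ by the ample divisor $(1-\gamma')\pi^*M+\gamma'H_1\le\pi^*M$. The quantities in (3) change by $O(\gamma')$ uniformly in $G$, because intersection with $H_1^d$ bounds the coefficients of $\Delta$ and the integral of $g_\Delta$. Take $\gamma'$ small and rational. ∎

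## 5. A barrier

We work on $\mathcal Y$. Let $\mathcal B$ be the space of smooth divisors whose finite part is supported on $\partial$. Call an effective $N\in\mathcal B$ *subharmonic* if
$$c_1(N)\,\omega^{d-1}\ge0,\qquad(M^{d-1}N|E)\ge0\ \text{ for every component }E\text{ of }\partial.$$
Such a divisor need not be nef, but (A2) still holds for it.

**Lemma 10.** If $N$ is subharmonic, then $\operatorname{vol}(M-N)\ge M^{d+1}-(d+1)M^dN$.

*Proof.* Put $L_\tau=M-\tau N$. For a real $(1,1)$-form $\theta$, let $\theta^d_+$ equal $\theta^d$ where $\theta>0$, and zero elsewhere. We show that every effective $N\in\mathcal B$ satisfies
$$\frac{M^{d+1}-\operatorname{vol}(M-N)}{d+1}\le\int_0^1\Big(\sum_EN(E)\operatorname{vol}(L_\tau|_E)+\int g_N\,c_1(L_\tau)^d_+\Big)d\tau.\tag{5.1}$$
This suffices. Indeed, for subharmonic $N$, inequality (2.2) on $E$ gives $\operatorname{vol}(L_\tau|_E)\le(M^d|E)$. The arithmetic–geometric mean inequality gives $c_1(L_\tau)^d_+\le\omega^d$.

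By continuity, assume $N$ has rational coefficients. Let $\tau$ and $s>0$ be rational, and let $k$ be sufficiently divisible. Here $o(1)$ refers to $k\to\infty$ followed by $s\to0$, uniformly in $\tau$.

*The finite part.* Give each boundary component a smooth nonnegative Green function. Pass from $H^0(kL_\tau)$ to $\Gamma=H^0(kL_{\tau+s})$ by subtracting one component at a time, so that $E$ is subtracted $skN(E)$ times. Each successive quotient embeds in some $H^0(E,kL_\tau-Q)$, where $Q$ is the part already subtracted.

A section of $kL_\tau$ of norm at most $2$ that vanishes on $Q$ has norm at most $e^{o(1)k}$ as a section of $kL_\tau-Q$. To see this, apply the maximum principle on discs of radius at most $r$ whose boundaries avoid $\partial$, as in Lemma 5. The loss is at most $e^{Crk+C_rsk}$.

Now multiply by powers of fixed small sections of the bundles $C'M+E'$ that do not vanish on $E$. This maps the restrictions to $E$ injectively into $\hat H^0(k(L_\tau+o(1)M)|_E)$. Apply the pigeonhole principle at each step to differences of elements of $\hat H^0(kL_\tau)$. The logarithm of the number of elements of $\Gamma$ with $kL_\tau$-norm at most $2$ is then at least
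$$\log\#\hat H^0(kL_\tau)-\frac{sk^{d+1}}{d!}\Big(\sum_EN(E)\operatorname{vol}(L_\tau|_E)+o(1)\Big).$$

*The metric.* On $\Gamma_{\mathbb R}$ consider the increasing family of norms
$$\|f\|_t^2=\int|f|^2e^{-2kg_{L_t}}\omega^d,\qquad\tau\le t\le\tau+s.$$
Cover the first unit ball by translates of the last. This shows that the logarithmic count of lattice points drops by at most the logarithm of the ratio of their volumes, plus $O(k^d\log k)$. The same error covers the comparisons with supremum norms at the endpoints, by the submean inequality.

Differentiating the Gram determinant, the logarithm of the volume ratio is $k\int_\tau^{\tau+s}\int g_N\,b_t\,dt$, where
$$b_t=\sup_{f\in\Gamma_{\mathbb C},\,\|f\|_t=1}|f|^2e^{-2kg_{L_t}}\,\omega^d.$$
Since $\operatorname{div}f+kL_t$ is effective, locally $|f|^2e^{-2kg_{L_t}}=e^{2u-2k\phi}$, with $u$ plurisubharmonic and $\phi$ a smooth potential of $c_1(L_t)$. Remove the pluriharmonic part of the second-order Taylor polynomial of $\phi$, and diagonalize the rest. The submean inequality on polydiscs of radius $\rho/\sqrt k$, with $k\to\infty$ and then $\rho\to\infty$, gives the local Morse bounds of [B1]:
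$$b_t=O(k^d)\,\omega^d,\qquad\limsup_k d!\,k^{-d}b_t\le c_1(L_t)^d_+.$$
The function $g_N$ is integrable, so Fatou's lemma applies. Combine the two parts and sum over a fine partition of $[0,1]$ to obtain (5.1). ∎

**Lemma 11.** Every subharmonic $N$ satisfies
$$\operatorname{out}(N)\le C\sqrt\eta\,M^dN,\qquad\int c_1(N)\,\omega^{d-1}\le C_1M^dN.$$

*Proof.* Assume $N\ne0$, normalize $M^dN=1$, and put $\tau=\sqrt\eta$. By Lemma 10, $M-\tau N$ is big. Each nonzero $G\in\hat H^0(k(M-\tau N))$ gives a divisor $\Delta=M-\frac1k\log|G|\ge\tau N$.

The finitely many coefficients of $\Delta$ occurring in $\operatorname{in}(\Delta)$ range over a bounded box. Divide it into small cubes. The sections belonging to one of the cubes already account for the whole volume. The lower corner of that cube is an effective vertical divisor $Q$ such that
$$\operatorname{vol}(M-\tau N-Q)=\operatorname{vol}(M-\tau N),$$
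and such that some $\Delta$ has $\operatorname{in}(\Delta)\le M^dQ+\tau^2$. By (2.2) and Lemma 10,
$$M^{d+1}-\tau-M^dQ\ge M^{d+1}\Big(1-\frac{(d+1)\tau}{M^{d+1}}\Big)^{1/(d+1)}\ge M^{d+1}-\tau-C\tau^2.$$
Thus $M^dQ\le C\tau^2$. Proposition 9(3) gives $\tau\operatorname{out}(N)\le\operatorname{out}(\Delta)\le\eta+C\tau^2$, which is the first inequality.

For $E\not\subset\partial$ we also have $(M^{d-1}N|E)\ge0$, since $N|_E$ is effective. The big divisor $M-c$ is linearly equivalent to an effective one. So (2.1) gives $M^{d-1}N(M-c)\ge0$, which is the second inequality. ∎

**Proposition 12.** For small $\eta$ there are an effective $Z\in\mathcal B$ with $g_Z>0$ and a smooth function $\sigma\ge0$, supported in $\operatorname{supp}\chi$, such that $\int\sigma\,\omega^d\le C\sqrt\eta$ and
$$\begin{aligned}(M^{d-1}(M+Z)|E)&<0\quad\text{for every component }E\text{ of }\partial,\\ c_1(M+Z)\,\omega^{d-1}&<(\chi+\sigma)\,\omega^d.\end{aligned}\tag{5.2}$$

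*Proof.* Put $I(N)=\int\chi g_N\,\omega^d$, so that $M^dN=I(N)+\operatorname{out}(N)$. For subharmonic $N$ and small $\eta$, Lemma 11 gives
$$M^dN\le2I(N),\qquad\int c_1(N)\,\omega^{d-1}\le2C_1I(N).\tag{5.3}$$
Let $\kappa=4C_1$, and define on $\mathcal B$
$$\mathcal PN=\Big(\kappa\chi g_N\,\omega^d-c_1(N)\,\omega^{d-1},\ \big(-(M^{d-1}N|E)\big)_{E\subset\partial}\Big).$$
Pair a top form $\theta$ and a vector $(b_E)$ with $N'\in\mathcal B$ by $\int g_{N'}\theta+\sum b_EN'(E)$. By (2.1), the pairing $\langle\mathcal PN,N'\rangle$ is symmetric.

We claim that $\mathcal P$ is bijective and that its inverse preserves nonnegativity. The function $\chi$ is not identically zero on any component. By the maximum principle and the Fredholm alternative, the operator $u\mapsto\kappa\chi u\,\omega^d-dd^cu\wedge\omega^{d-1}$ therefore has an inverse that preserves nonnegativity.

Each boundary component $E$ thus has a unique lift $\bar E\in\mathcal B$ for which the first entry of $\mathcal P\bar E$ vanishes. By the minimum principle, $\bar E\ge0$. The matrix $\Omega=((M^{d-1}\bar E|E'))_{E,E'}$ is symmetric, with nonnegative off-diagonal entries.

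Suppose $\Omega$ is not negative definite. Perron–Frobenius gives a nonzero $a\ge0$ with $\Omega a\ge0$. Then $N=\sum a_E\bar E$ is subharmonic, and $\int c_1(N)\omega^{d-1}=\kappa I(N)$. By (5.3), $I(N)=0$, so $M^dN=0$ and $N=0$. This is a contradiction. Hence $\Omega$ is negative definite, and $-\Omega^{-1}$ has nonnegative entries.

To solve $\mathcal PN=(\theta,b)$, first find a function $u$ giving the first entry. Then add $\sum a_E\bar E$, where $-\Omega a=(b_E+\int_Eu\,\omega^{d-1})_E$. This proves the claim.

Now set
$$Z_0=\mathcal P^{-1}\big((1-\chi)\omega^d,\ ((M^d|E))_E\big),\qquad N_1=1+\mathcal P^{-1}\big(0,\ (\textstyle\int_E\omega^{d-1})_E\big).$$
Then $g_{N_1}\ge1$ and $\mathcal PN_1=(\kappa\chi\omega^d,0)$, so $N_1$ is subharmonic. By (5.3), $\kappa(I(N_1)-\int\chi\omega^d)\le2C_1I(N_1)$, whence $I(N_1)\le C$. Symmetry and Lemma 11 give
$$\kappa I(Z_0)=\operatorname{out}(N_1)\le C\sqrt\eta.$$
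Add a small positive multiple of $\mathcal P^{-1}(\omega^d,(1)_E)$ to $Z_0$, call the result $Z$, and put $\sigma=\kappa\chi g_Z$. Then (5.2) holds. Adding a small positive constant to $Z$, with $\sigma$ unchanged, preserves it. ∎

## 6. Cutting down to a curve

The curvature inequality in (5.2) concerns only a trace, so it does not restrict directly to hypersurfaces. The next lemma supplies a correction.

**Lemma 13.** Let $M$ be a positive line bundle with curvature $\omega$ on a compact complex manifold $Y$ of dimension $j\ge2$. Let $s_k$ satisfy the bounds in (A5) up to fixed constants, and put $Y_k=\{s_k=0\}$. Let $\theta$ be a smooth real $(1,1)$-form with $\theta\,\omega^{j-1}=b\,\omega^j$. There are smooth functions $u_k$ on $Y_k$ with $\sup|u_k|\to0$ and
$$(\theta+dd^cu_k)\,\omega^{j-2}=(b+u_k)\,\omega^{j-1}\quad\text{on }Y_k.$$

*Proof.* Replacing $\theta$ by $\theta-b\omega$, assume $b=0$. Write $\theta\,\omega^{j-2}=a_k\omega^{j-1}$ on $Y_k$. The functions $a_k$ are uniformly bounded. We use the metric $k\omega$, in which the $Y_k$ have uniformly bounded geometry.

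About any sequence of points, a subsequence of the $s_k$ converges, in suitable coordinates and frames, to an entire function $s$ on $\mathbb C^j$. It satisfies the same bounds for the norm $|s|e^{-\varphi}$, where $\varphi=\pi|z|^2/2$. The $Y_k$ converge locally smoothly to $\Sigma=\{s=0\}$.

*The hypersurface $\Sigma$ is connected.* Suppose $\Sigma=\Sigma_0\sqcup\Sigma_1$, with both parts closed and nonempty. By transversality they are a positive distance apart, and $|s|e^{-\varphi}$ is bounded below outside any uniform neighbourhood of $\Sigma$. Choose a bounded function $\xi$ with bounded derivatives, equal to $0$ and $1$ on uniform neighbourhoods of $\Sigma_0$ and $\Sigma_1$ respectively.

The form $\alpha=\bar\partial\xi/s$ is $\bar\partial$-closed, is $O(e^{-\varphi})$, and has rapidly decreasing derivatives. The Cauchy transform in $z_1$ solves $\bar\partial w=\alpha$, with $w\to0$ at infinity and $|w(0,z')|\le Ce^{-\varphi(0,z')}$. A solution tending to zero is unique. Since $j\ge2$, rotating coordinates gives $|w|\le Ce^{-\varphi}$ everywhere. Then $\xi-sw$ is a bounded entire function taking both values $0$ and $1$, a contradiction.

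*An averaged inequality.* Fix $\epsilon>0$ and a radial bump function $\rho\ge0$. The function $\log|s|-\varphi$ is uniformly bounded in $L^1$ on unit balls. By Poincaré–Lelong, for constant forms $\theta_0$,
$$\int_\Sigma\rho(z/\ell)\,\theta_0\,\omega^{j-2}=\int_{\mathbb C^j}\rho(z/\ell)\,\theta_0\,\omega^{j-1}+O(\ell^{2j-2}).$$
So we can fix $\ell$ such that, in every limit, the limit of $a_k$ has $\rho(\cdot/\ell)$-weighted mean on $\Sigma$ of modulus less than $\epsilon$.

Let $\rho_x$ be the corresponding bump function centred at $x\in Y$. There is $C'$ such that, for all $k\ge C'$, all $x$, and all smooth real $y$ on $Y_k$,
$$\Big|\int_{Y_k}\rho_xa_ky^2\Big|\le\epsilon\int_{Y_k}\rho_xy^2+C'\int_{Y_k\cap B(x,C')}|\nabla y|^2.$$
Otherwise take counterexamples with $C'\to\infty$ and $\int\rho_xy^2=1$. Since $\Sigma$ is connected, the Poincaré inequality makes a subsequence converge locally in $L^2$ to a nonzero constant. This contradicts the choice of $\ell$. Integrating over $x$ gives, for large $k$,
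$$\Big|\int_{Y_k}a_ky^2\Big|\le2\epsilon\int_{Y_k}y^2+C''\int_{Y_k}|\nabla y|^2.\tag{6.1}$$

*The equation.* It reads $u_k-\lambda k\Delta u_k=a_k$, with a dimensional constant $\lambda>0$. It has a unique solution, and $|u_k|\le\sup|a_k|$. Elliptic estimates bound $\nabla u_k$ uniformly.

Multiply the equation by $y^2$, where $y=e^{\beta u_k}$ and $\beta=2\lambda k/C''$. Integration by parts and (6.1) give
$$\int_{Y_k}(u_k-2\epsilon)e^{2\beta u_k}\le0.$$
If $\max u_k\ge4\epsilon$, then $u_k\ge3\epsilon$ on a set whose volume is bounded below. The total volume is $O(k^j)$, so $e^{2\beta\epsilon}=O(k^j)$. This fails for large $k$. The same argument applies to $-u_k$. ∎

**Lemma 14.** Let $M$ be ample on a projective arithmetic variety, and let $E_1,\dots,E_r$ be integral closed subschemes of dimension at least $2$. There is $c>0$ with the following property for all large, sufficiently divisible $k$. Every real section of $kM$ of norm at most $2$ lies within $e^{-ck}$ of an integral section $s$ such that each $E_i\cap\{s=0\}$ is irreducible of codimension one in $E_i$.

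*Proof.* Assume $M$ very ample. Charles and Poonen [CP] prove that, on an irreducible variety of dimension at least $2$ over a finite field, the proportion of degree $k$ hypersurface sections that are irreducible of codimension one tends to $1$. So congruence conditions on $s$ handle the vertical $E_i$.

For each horizontal $E=E_i$, choose a separate large prime $q$. The normalization $\tilde E$ is a scheme over the integers of its constant field. Its fibre at a prime above $q$ is integral and birational to a component $W$ of $E_{\mathbb F_q}$. Moreover $E$ is smooth over $\mathbb Z$ along a dense open subset of $W$.

Some power of $M$ has a section $t$ whose zero set on $W$ is irreducible of codimension one, with generic point $w$ in that open subset. This follows from [CP] if $\dim W\ge2$, and from finiteness of $\operatorname{Pic}^0(W)$ if $W$ is a curve. Impose the Eisenstein condition
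$$s\equiv t^l+qt'\pmod{I_W^2},\qquad l\ge2,\quad t'(w)\ne0.$$
Then $s$ is a regular parameter of $E$ at $w$, so only one component of its divisor passes through $w$. Every horizontal component on $\tilde E$ meets the chosen fibre in codimension one, and hence passes through $w$. So there is exactly one horizontal component.

It remains to ensure that $s$ vanishes identically on no component of a closed fibre of a horizontal $E_i$. At the finitely many primes already used, this is compatible with our congruences. At primes below vertical $E_i$ it is a condition of density one. At $q$, we prescribe nonzero values at finitely many closed points outside $W$. For large $k$, all these conditions hold on some residue class modulo a fixed integer $m$.

The lattice $H^0(kM)$ is generated by polynomially many sections $e_\nu$ of norm at most $e^{-3ck}$. Round the given real section to $s_0$ in the required class. Put $s=s_0+m\sum b_\nu e_\nu$, with independent uniform integers $1\le b_\nu\le e^{ck}$. The total error is at most $e^{-ck}$.

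Let $W'$ be a component of a fibre over $p\nmid m$. Restriction to $W'$ has rank at least $k$, so $s$ vanishes on $W'$ with probability at most $(1/p+2e^{-ck})^k$. The number of components in a fibre is bounded. Intersecting $\operatorname{div}(s|_{E_i})$ with a power of $M$ shows that vanishing is possible only for $p\le e^{Ck}$. The sum of these probabilities tends to zero. ∎

**Proposition 15.** There is an integral horizontal surface $\mathcal C\subset\mathcal Y$, with smooth generic fibre and not contained in a prescribed proper closed subset, with the following properties.

1. A positive multiple of $\omega|_{\mathcal C(\mathbb C)}$ lies in a prescribed weak neighbourhood of $\omega^d$.
2. After adding a smooth function, $Z|_{\mathcal C}$ is effective and satisfies (5.2) with $d=1$.

*Proof.* We lower the relative dimension $j$ one step at a time, keeping (5.2) and $g_Z>0$. Write $\mathcal Y$ for the current variety and suppose $j\ge2$.

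Complex conjugation permutes the components of $\mathcal Y(\mathbb C)$ freely. We work on one component of each pair and extend by conjugation. Thus (A5) supplies real sections $s_k$.

Add $k^{-j-1}\sum\zeta_\nu e_\nu$ to $s_k$, where $(e_\nu)$ is an orthonormal basis of sections and the $\zeta_\nu$ are independent and uniform on the unit circle. This perturbation has norm $O(1/k)$. By Jensen's formula, the expectation of $\log\|s_k(z)\|$ is now at least $-C\log k$ at every point. So some choice has $\|\log\|s_k\|\|_{L^1}=O(\log k)$ on $\mathcal Y(\mathbb C)$ and on $E(\mathbb C)$ for every horizontal boundary component $E$.

Round $s_k$ by Lemma 14, applied to $\mathcal Y$ and all its boundary components. The bounds in (A5) persist up to constants. The functions $k^{-1}\log\|s_k\|$ still tend to zero in measure on $\mathcal Y(\mathbb C)$ and on each $E(\mathbb C)$. By compactness of quasi-plurisubharmonic functions on resolutions, they tend to zero in $L^1$.

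The reduced zero scheme $\mathcal Y_k$ is integral, with smooth generic fibre. By Poincaré–Lelong, $k^{-1}\omega^{j-1}|_{\mathcal Y_k}\to\omega^j$. In particular, $\mathcal Y_k$ is eventually not contained in any given proper closed subset.

Take $u_k$ from Lemma 13 with $\theta=c_1(M+Z)$, and put $Z_k=Z|_{\mathcal Y_k}+u_k$. For large $k$, we have $g_{Z_k}>0$ and the curvature inequality in (5.2) holds.

The boundary components of $\mathcal Y_k$ are the irreducible sets $E\cap\mathcal Y_k$. The cycle $E\cdot\operatorname{div}s_k$ is a positive multiple of such a component, and
$$\begin{aligned}\tfrac1k\big(M^{j-2}(M+Z_k)\,\big|\,E\cdot\operatorname{div}s_k\big)={}&(M^{j-1}(M+Z)|E)\\&+\tfrac1k\int_{E(\mathbb C)}\log\|s_k\|\,\theta\,\omega^{j-2}+O(\sup|u_k|).\end{aligned}$$
This is negative for large $k$, which completes the step. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Fix $0\ne f_1\in A$. Choose $\mathcal C$ by Proposition 15, contained in neither $\partial$ nor $\{f_1=0\}$. Let $\mathcal V$ be its normalization with the boundary removed. The generic fibre of $\mathcal V$ is not projective, because a complete intersection curve of ample divisors meets the horizontal boundary.

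Let $0\ne f\in\mathcal O(\mathcal V)$. On a suitable blow-up, $N=\max(0,\log|f|)$ is nef and effective, with finite part supported on the boundary. The divisor $N-\log|f|$ is effective, with Green function $\log^+|1/f|$. Using in turn the nefness of $M$, the effectivity of $Z$, and (5.2), we get
$$\int\log^+|1/f|\,\omega\le M\cdot N\le(M+Z)\cdot N\le\int\log^+|f|\,(\chi+\sigma)\,\omega.$$
Since $\chi\le1$, it follows that
$$\int\chi\log|f|\,\omega+\int\sigma\log^+|f|\,\omega\ge0.\tag{7.1}$$

Consider the weak-$*$ compact convex set $\{0\le\phi\le1\}\subset L^\infty(\omega)$, and on it the continuous affine functionals
$$\ell_f(\phi)=\int\log|f|\,(\chi+\phi\sigma)\,\omega.$$
By (7.1), each $\ell_f$ is nonnegative somewhere. We claim that one $\phi$ makes them all nonnegative. Otherwise compactness and separation give a finite positive rational combination that is negative everywhere. This is impossible, because $\ell_f+\ell_{f'}=\ell_{ff'}$. By averaging, take $\phi$ conjugation-invariant.

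The measure $(\chi+\phi\sigma)\omega$ has compact support in the preimage of $U$. Take $\eta$ small and use Propositions 9(2), 12 and 15(1). Then a positive multiple $\nu$ of this measure satisfies
$$\Big|\int\psi\,d\nu-\int\psi\,d\mu\Big|\le5\varepsilon\|\psi\|\qquad(\psi\in\Psi).$$
In particular, its mass is within $5\varepsilon\|\mathbf 1\|$ of $1$.

Apply (A6) to the normalization of $\nu$, and map the resulting points to $\mathcal U$. We obtain an integral point $x$ with $f_1(x)\ne0$, with all conjugates in $U$, and with
$$\Big|\int\psi\,d\delta_x-\int\psi\,d\mu\Big|\le20\|\mathbf 1\|\,\varepsilon\,\|\psi\|\qquad(\psi\in\Psi).$$
Here $\Psi$, $\varepsilon$ and $f_1$ are arbitrary, and $A$ is countable. A diagonal argument proves (b). ∎

**Proof of Corollary 2.** If $\|f\|_K<1$, every integral point with all conjugates in $\{|f|<1\}$ is a zero of $f$. So the alternatives are exclusive.

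Suppose (1) fails, and let $f_1,\dots,f_r\in A$ be nonzero. Consider the convex hull of the vectors $(\log|f_i(z)|)_i$, for $z\in K$ with $\prod f_i(z)\ne0$. It has distance zero from the nonnegative orthant. Otherwise separation gives $a_i\ge0$ with $\sum a_i\log|f_i|\le-c<0$ at those points. Increasing the $a_i$ slightly to positive rationals and clearing denominators gives a function as in (1).

By upper semicontinuity and compactness, some probability measure on $K$ therefore satisfies (a). Symmetrize it and apply Theorem 1. ∎

**Proof of Corollary 3.** The countably many Borel sets $G_{\mathfrak p}$ partition $\mathbb C^m$.

Suppose the inequalities hold. Each nonzero restriction $\mu|_{G_{\mathfrak p}}$, once normalized, satisfies (a) for $A=\mathbb Z[x]/\mathfrak p$. In positive dimension, Theorem 1 approximates it by orbits in a fixed ball. In dimension zero, (a) makes $A$ discrete in $A\otimes\mathbb R$, so $A$ is an order. Applying (a) to units and their inverses, Dirichlet's theorem shows that the measure is uniform on the orbit. Rational convex combinations now approximate $\mu$.

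Conversely, let $\mathcal I$ be the weak closure of the set of orbit measures supported in a fixed closed ball. By Noetherianity, every sequence of integral points has a subsequence that is generic in some $\operatorname{Spec}\mathbb Z[x]/\mathfrak p$. By the argument for (b)⇒(a), every member of $\mathcal I$ satisfies (a) for some $\mathfrak p$, and is therefore concentrated on $G_{\mathfrak p}$. So it satisfies all the stated inequalities. An integer measure lies in the closed convex hull of some such compact set $\mathcal I$, and so is the barycentre of a probability measure on $\mathcal I$. Integrating the inequalities finishes the proof. ∎
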